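# Identification of the speed and of the source in photoacoustic models driven by a random pressure

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $u$ solve $\partial_t^2u=c^2\Delta u$ in $\mathbb R^n$, $n\ge2$, with $u(0)=f$ and $\partial_tu(0)=0$, where $f$ and $c-1$ are supported in a strictly convex domain. We ask whether the boundary values of this single wave determine both $c$ and $f$. We prove that they determine the lens data of every non-trapping speed, provided that $f$ avoids an exceptional set. This set is meagre in each Sobolev space $H^s$, $s\ge1$, and negligible for all translates of a large class of Gaussian laws. Hence the data determine $(c,f)$, among all pairs, when $c$ is simple or, for $n\ge3$, is non-trapping and admits a convex foliation. For sources with a stationary texture we obtain an almost sure limit for quadratic variations of the data, and uniqueness within this class for every non-trapping speed.

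**Résumé.** Nous cherchons à déterminer la vitesse $c$ et la pression initiale $f$ à partir des valeurs au bord d'une seule onde. Pour $f$ générique, au sens de Baire comme au sens gaussien, ces valeurs déterminent la relation de diffusion et les temps de parcours de toute vitesse non captive. Elles déterminent donc le couple $(c,f)$ lorsque $c$ est simple ou, si $n\ge3$, non captive et munie d'un feuilletage convexe. Pour des sources à texture stationnaire, la convergence presque sûre de variations quadratiques donne l'unicité dans cette classe pour toute vitesse non captive.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$ be a bounded domain. In photoacoustic tomography the pressure is the solution $u=u_f^c$ of

$$\partial_t^2u=c^2(x)\Delta u,\qquad u(0,\cdot)=f,\qquad \partial_tu(0,\cdot)=0,\tag{1}$$

and one records $\mathcal M_cf:=u|_{(0,T)\times\partial\Omega}$. When the speed $c$ is known, the recovery of $f$ is well understood [18]. In practice $c$ is unknown, and it is a long-standing question whether the same record determines it too (see [11]). Some hypothesis on $f$ is necessary, since $f=0$ produces no signal. Our purpose is to show that it is enough for $f$ to be typical.

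Finch and Hickmann [7] related the question to transmission eigenvalues and answered it for radial non-trapping speeds in odd dimension. Liu and Uhlmann [16], Knox and Moradifam [13] and Kian and Uhlmann [12] proved uniqueness under structural assumptions, such as harmonicity, piecewise constancy or an ordering of the two speeds being compared. Stefanov and Uhlmann recovered $c$ when $f$ is known [19], and showed that the linearized joint problem is unstable [20]. Related results concern dimension one [5], and potentials on closed manifolds with generic data [6]. We know of no earlier theorem, for $n\ge2$, which recovers an arbitrary simple speed and an unknown source among all competing smooth speeds and all sources.

The estimation method of Section 3.2 comes from the statistics of fractional diffusions. Berzin and León [2] observe one trajectory of $\mathrm dX=\sigma(X)\,\mathrm db_H+\mu(X)\,\mathrm dt$ through a filter of small width. The smoother terms disappear from the normalized variations of the filtered path, and the almost sure limit exhibits the coefficient $\sigma(X(t))$. Here the fine structure of $f$ is the noise, its deterministic part is the drift, and $c$ is the coefficient.

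In Section 3.1 we use an increment adapted to the rays. Each oscillation of $f$ leaves $\Omega$ through both ends of a ray. A wrong speed pairs these ends wrongly, and so forces $f$ to repeat its own fine structure at two different places in phase space. We show that the quadratic variation of the corresponding increment is too large for this to happen, simultaneously for all smooth speeds. This gives the lens data, and known rigidity theorems then give $c$.

Travel times have been extracted from noise before: by Helin, Lassas and Oksanen [8, 9] from one boundary source that is pseudorandom or white noise, and by Bardos, Garnier and Papanicolaou [1] from sources that are stationary in time. In (1) the source is unknown, interior and instantaneous, and nothing is assumed about the law of its competitor.

In Section 3.2 we prove the counterpart of the functional estimation theorem of [2]. If $f$ has a stationary texture, the quadratic variations of the data give the value of $c$ along each ray. A symplectic argument then yields uniqueness without any rigidity theorem. The recovery of the symbol of a covariance from one realization, in a known background, goes back to Lassas, Päivärinta and Saksman [15].

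## 2. Hypothesis and notation

We suppose that $n\ge2$ and that $\partial\Omega$ is smooth, with positive definite second fundamental form and outer normal $\nu$. We set $\Omega_e:=\mathbb R^n\setminus\overline\Omega$. Let $\mathcal C$ be the set of smooth positive functions on $\mathbb R^n$ equal to $1$ on $\Omega_e$. Let $H^s_\Omega$ be the space of real $f\in H^s(\mathbb R^n)$ supported in $\overline\Omega$.

Solutions of (1) are even in $t$. So if $f,f'\in H^1_\Omega$ and $\mathcal M_cf=\mathcal M_{c'}f'$, uniqueness for the exterior Dirichlet problem gives

$$u^c_f=u^{c'}_{f'}\quad\text{on }(-T,T)\times\Omega_e.\tag{2}$$

We denote by $\Gamma_t$ and $\Gamma'_t$ the Hamiltonian flows of $c(x)|\xi|$ and $c'(x)|\xi|$ on $\mathbb R^n\times(\mathbb R^n\setminus0)$. They commute with dilations of $\xi$, so they also act on $S:=\mathbb R^n\times\mathbb S^{n-1}$. The *rays* of $c$ are the trajectories of $\Gamma_t$; they project to the unit speed geodesics of $c^{-2}\mathrm dx^2$. A point $\rho=(x,\xi)$ lies *over* a set $A$ if $x\in A$, and we write $-\rho:=(x,-\xi)$.

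Rays are straight outside $\Omega$. Hence a ray tangent to $\partial\Omega$ is a line that does not enter $\Omega$, and a ray that leaves $\Omega$ never returns. Put

$$\partial_-:=\{(x,e)\in S:\ x\in\partial\Omega,\ e\cdot\nu(x)\le0\}.$$

For $v\in\partial_-$, let $\ell_c(v)$ be the time that its ray spends in $\Omega$. When this time is finite, let $\alpha_c(v):=\Gamma_{\ell_c(v)}v$. The pair $(\ell_c,\alpha_c)$ forms the *lens data* of $c$. The speed is *non-trapping* if every ray leaves $\overline\Omega$. In that case $\ell_c$ is continuous, and we denote its maximum by $\ell_c^*$.

We consider two geometric hypotheses.

**(H1)** Each ray of $c$ through $\Omega$ is a shortest path between its two points on $\partial\Omega$.

**(H2)** $n\ge3$, and there is a smooth function $\mathsf r:\overline\Omega\to[0,\infty)$ and a number $t_0>0$ with the following properties. The level sets $\{\mathsf r=t\}$, $0\le t<t_0$, are regular and strictly convex for $c^{-2}\mathrm dx^2$, with the orientation of $\{\mathsf r=0\}=\partial\Omega$. Their union is dense in $\Omega$.

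Simple speeds, in particular those close to $1$ in $C^2$, are non-trapping and satisfy (H1). Hypothesis (H2) allows conjugate points.

We shall use three known theorems. The first is the propagation of singularities ([10], Chapter XXIII).

**Theorem 2.1.** *Let $w$ be a real solution of $\partial_t^2w=c^2\Delta w$ with compactly supported Cauchy data, and set*

$$\Sigma_t(w):=\{(x,e)\in S:\ (t,x;-c(x),e)\in\mathrm{WF}(w)\}.$$

*Then $\Sigma_t(w)=\Gamma_t\Sigma_0(w)$. If $w=u^c_g$, then $\Sigma_0(w)=\mathrm{WF}(g)\cap S$.*

**Theorem 2.2** ([18]). *Let $c\in\mathcal C$, and suppose that $T$ exceeds the distance, in the metric $c^{-2}\mathrm dx^2$, from every point of $\overline\Omega$ to $\partial\Omega$. Then $\mathcal M_c$ is injective on $H^1_\Omega$.*

This applies when $c$ is non-trapping and $T>\ell_c^*/2$.

**Theorem 2.3** ([21]). *If $c\in\mathcal C$ satisfies (H2) and $c'\in\mathcal C$ has the same lens data, then $c'=c$.*

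The random part of the source is a centered Gaussian element $G$ of $H^1_\Omega$, with Cameron–Martin space $\mathcal H$. We ask that it be nondegenerate in the following sense.

**(H3)** There is an integer $q$ such that, for every ball $B$ with $\overline B\subset\Omega$, one has $C_c^\infty(B)\subset\mathcal H$ and $\|g\|_{\mathcal H}\le C_B\|g\|_{H^q}$ on $C_c^\infty(B)$.

For example, let $r>1$ and let $G_r$ be the stationary field with covariance

$$\int e^{i(x-y)\cdot\xi}\langle\xi\rangle^{-2r-n}\,\mathrm d\xi,\qquad\langle\xi\rangle:=(1+|\xi|^2)^{1/2}.$$

Let $\chi\in C^\infty(\mathbb R^n)$ be positive on $\Omega$ and zero elsewhere. Then $\chi G_r\in H^s_\Omega$ almost surely for all $s<r$. It satisfies (H3) for any $q\ge r+n/2$, since the Cameron–Martin space of $G_r$ is $H^{r+n/2}$.

The letter $\mathbf C$ denotes a constant that may change from line to line. Fourier transforms are unitary unless written out explicitly.

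## 3. Results

### 3.1. Simultaneous determination of $c$ and of $f$

We call $f\in H^1_\Omega$ *revealing* if the following holds. For every non-trapping $c\in\mathcal C$, every $T>\ell_c^*/2$, every $c'\in\mathcal C$ and every $f'\in H^1_\Omega$, the equality $\mathcal M_cf=\mathcal M_{c'}f'$ implies that $c$ and $c'$ have the same lens data.

**Theorem 3.1.**

(1) *If $G$ satisfies (H3) and $f_*\in H^1_\Omega$ is arbitrary, then $f_*+G$ is almost surely revealing.*

(2) *For every $s\ge1$, the revealing elements of $H^s_\Omega$ contain a dense $G_\delta$ subset of $H^s_\Omega$.*

**Theorem 3.2.** *Let $f$ be revealing. Let $c\in\mathcal C$ be non-trapping and satisfy (H1) or (H2), and let $T>\ell_c^*/2$. Then, for all $c'\in\mathcal C$ and $f'\in H^1_\Omega$,*

$$\mathcal M_cf=\mathcal M_{c'}f'\quad\Longrightarrow\quad c'=c\ \text{ and }\ f'=f.$$

**Remark 1.** *The exceptional set does not depend on $c$. No geometric condition is imposed on $c'$, and no genericity on $f'$.*

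**Remark 2.** *The perturbation $G$ may be as small as one wishes in any given Sobolev norm. The time $\ell_c^*/2$ is the one needed for all singularities of $f$ to reach the detectors.*

**Proof of Theorem 3.1.** Suppose that $f$ is not revealing, and let $c,T,c',f'$ be as in the definition, with equal data and different lens data. Steps 1 to 3 place $f$ in one of countably many closed sets. Step 4 shows that these sets are negligible.

*Step 1. A ray on which the speeds disagree.* Fix a rational $\tau$ with $\ell^*_c/2<\tau<T$. For $v\in\partial_-$, let $\rho(v):=\Gamma_{\ell_c(v)/2}v$ be the midpoint of its ray. Both points $\Gamma_{\pm\tau}\rho(v)$ lie over $\Omega_e$. Consider the closed set

$$Z:=\{v\in\partial_-:\ \Gamma'_{2\tau}\Gamma_{-\tau}\rho(v)=\Gamma_\tau\rho(v)\}.$$

It contains the tangent vectors. The two flows coincide outside $\Omega$, so the lens data of $c$ and $c'$ agree at every $v\in Z$. Thus $Z\ne\partial_-$.

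Since $\partial_-$ is connected, some $v_0\in Z$ is a limit of points $v\notin Z$. At $v_0$, the point $\Gamma'_{2\tau}\Gamma_{-\tau}\rho(v_0)$ lies over $\Omega_e$ and differs from $\Gamma_\tau(-\rho(v_0))$. These two conditions are open. Taking $v\notin Z$ close to $v_0$, we obtain a point $\rho=\rho(v)$ over $\Omega$ such that

$$\Gamma_{-\tau}\rho\ \text{ and }\ \Gamma'_{2\tau}\Gamma_{-\tau}\rho\ \text{ lie over }\Omega_e,\qquad\Gamma'_{2\tau}\Gamma_{-\tau}\rho\notin\{\Gamma_\tau\rho,\ \Gamma_\tau(-\rho)\}.\tag{3}$$

*Step 2. An increment that is regular on $f$.* For $g\in H^0_\Omega$, let $z_g$ be the solution of the wave equation with speed $c'$ which has the same Cauchy data as $u^c_g$ at time $\tau$. Given a real $\psi\in C_c^\infty(\mathbb R\times\Omega_e)$, define the increment

$$Lg=L_{c,c'}\,g:=\psi\cdot(u_g^c-z_g).$$

It compares the wave with the one obtained by running the speed $c'$ backwards from time $\tau$. By the energy estimates, $L$ is bounded from $H^j_\Omega$ to $H^j(\mathbb R^{1+n})$ for every integer $j\ge0$.

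Write $\Gamma_{-\tau}\rho=(y,e_-)$. The function $u^{c'}_{f'}-z_f$ solves the equation with speed $c'$. By (2), its Cauchy data at time $\tau$ vanish in $\Omega_e$, so it vanishes near $\{\tau\}\times\Omega_e$. Theorem 2.1 and (3) give

$$(y,e_-)\notin\Sigma_{-\tau}\big(u^{c'}_{f'}-z_f\big).$$

Using (2) near time $-\tau$, we deduce that $(-\tau,y;-1,e_-)\notin\mathrm{WF}(u^c_f-z_f)$.

We can therefore choose $\psi$ with $\psi(-\tau,y)\ne0$, and an open cone $V\subset\mathbb R^{1+n}$ containing $(-1,e_-)$, such that $w=Lf$ satisfies

$$\int_V\langle\zeta\rangle^{2j}|\hat w(\zeta)|^2\,\mathrm d\zeta<\infty\quad\text{for all }j.\tag{4}$$

Any sufficiently concentrated $\psi$ and any sufficiently narrow $V$ will do. So we may take them from countable families fixed in advance.

*Step 3. The increment detects oscillations.* By (3) and continuity, there are a small ball $B$ with rational center and radius $\varrho$, with $\overline B\subset\Omega$, and a direction $e$ in a fixed countable dense set, such that:

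(a) if $\rho_1\in\overline B\times\{e\}$ and $\Gamma_{-\tau}\rho_1=(y_1,e_1)$, then $\psi(-\tau,y_1)\ne0$ and $(-1,e_1)\in V$;

(b) the set $\Gamma'_{2\tau}\Gamma_{-\tau}(\overline B\times\{e\})$ lies over $\Omega_e$ and does not meet $\Gamma_\tau(\overline B\times\{e,-e\})$.

To each such ball we attach a function $b\in C_c^\infty(B)$ equal to $1$ on the concentric ball of radius $\varrho/2$. For real $\varphi\in L^2(\mathbb R/\mathbb Z)$, put

$$g_\varphi(x):=b(x)\,\varphi(2x\cdot e/\varrho).$$

We claim that

$$\text{if }Lg_\varphi\text{ satisfies (4), then }\varphi\text{ is smooth.}\tag{5}$$

Write $g=g_\varphi$. We have $\mathrm{WF}(g)\cap S\subset\overline B\times\{e,-e\}$, hence $\Sigma_\tau(u^c_g)\subset\Gamma_\tau(\overline B\times\{e,-e\})$. By finite speed of propagation, $z_g=u_g^c$ near $\{\tau\}\times\Omega_e$.

Let $\rho_1\in\overline B\times\{e\}$. By (b), $\Gamma'_{2\tau}\Gamma_{-\tau}\rho_1\notin\Sigma_\tau(z_g)$, and so $\Gamma_{-\tau}\rho_1\notin\Sigma_{-\tau}(z_g)$. By (a) and (4), the covector $(-\tau,y_1;-1,e_1)$ is not in $\mathrm{WF}(u^c_g-z_g)$ either. Therefore $\Gamma_{-\tau}\rho_1\notin\Sigma_{-\tau}(u^c_g)$, that is, $\rho_1\notin\mathrm{WF}(g)$.

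As $g$ is real, $-\rho_1\notin\mathrm{WF}(g)$ as well. Thus $g$ is smooth. The ball on which $b=1$ covers more than one period of $\varphi$, and (5) follows.

For integers $k,\lambda\ge1$ we introduce the quadratic variation and the space of oscillations

$$|w|_\lambda^2:=\int_{\zeta\in V,\ |\zeta|\ge\lambda^{1/(2k)}}|\hat w(\zeta)|^2\,\mathrm d\zeta,\qquad E_\lambda:=\operatorname{span}_{\mathbb R}\{\cos(2\pi j\,\cdot):\ \lambda<j\le2\lambda\}.$$

The next two lemmas are proved in the Appendix.

**Lemma 3.1.** *Under (5), there is an integer $k\ge1$ such that, for all large $\lambda$,*

$$|Lg_\varphi|_\lambda\ge\lambda^{-2k}\|\varphi\|_{L^2}\quad\text{for all }\varphi\in E_\lambda.\tag{6}$$

**Lemma 3.2.** *Fix $\tau,\psi$ and integers $m,R\ge1$. Consider the operators $L_{c,c'}:H^1_\Omega\to L^2$ for which $c,c'\ge1/R$ and $\|c\|_{C^{m+1}},\|c'\|_{C^{m+1}}\le R$. They are uniformly bounded. For $0<\delta<1$, every set of such operators contains a $\delta$-net, in operator norm, with at most $\exp(\mathbf C\delta^{-n/m})$ elements.*

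With $q$ as in (H3), set

$$N:=2k+q+1,\qquad m:=2nN.$$

For a tuple $\mathfrak t=(\tau,\psi,V,B,e,k,R)$, let $\mathcal K_{\mathfrak t}$ be the set of operators of Lemma 3.2 that satisfy (6) for all $\lambda\ge R$. Define

$$\mathcal N_{\mathfrak t}:=\Big\{g\in H^1_\Omega:\ \|g\|_{H^1}\le R,\ \ \inf_{L\in\mathcal K_{\mathfrak t}}|Lg|_\lambda\le\lambda^{-N}\text{ for all }\lambda\ge R\Big\}.$$

There are countably many tuples. Each $\mathcal N_{\mathfrak t}$ is closed, because the operators are uniformly bounded.

By (4), $|Lf|_\lambda$ decreases faster than every power of $\lambda$. Together with Lemma 3.1, this shows that $f\in\mathcal N_{\mathfrak t}$ when $R$ is large enough. So every non-revealing function belongs to $\bigcup_{\mathfrak t}\mathcal N_{\mathfrak t}$.

*Step 4. The quadratic variation cannot be small.* Fix $\mathfrak t$, $\lambda\ge R$ and $L\in\mathcal K_{\mathfrak t}$. The space $\{g_\varphi:\varphi\in E_\lambda\}$ has dimension $\lambda$. By (H3) it is contained in $\mathcal H$, and

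$$\|g_\varphi\|_{\mathcal H}\le\mathbf C\lambda^q\|\varphi\|_{L^2}.$$

Let $g_1,\dots,g_\lambda$ be an $\mathcal H$-orthonormal basis of this space. We can write

$$G=\sum_{i=1}^\lambda X_ig_i+G^\perp,$$

where $X$ is a standard Gaussian vector of $\mathbb R^\lambda$ independent of $G^\perp$ (see [3]). By (6),

$$\Big|L\sum_{i=1}^\lambda x_ig_i\Big|_\lambda\ge\mathbf C^{-1}\lambda^{-2k-q}|x|\qquad(x\in\mathbb R^\lambda).$$

Condition on $G^\perp$. The values of $X$ for which $|L(f_*+G)|_\lambda\le(R+2)\lambda^{-N}$ form a set of diameter at most $\mathbf C/\lambda$. For large $\lambda$, this set lies in a cube of side $1$. Therefore, uniformly in $L\in\mathcal K_{\mathfrak t}$,

$$\mathbb P\big(|L(f_*+G)|_\lambda\le(R+2)\lambda^{-N}\big)\le(2\pi)^{-\lambda/2}.\tag{7}$$

Now take a $\lambda^{-N}$-net of $\mathcal K_{\mathfrak t}$ as in Lemma 3.2. It has at most $\exp(\mathbf C\lambda^{1/2})$ elements. If $f_*+G\in\mathcal N_{\mathfrak t}$, the event in (7) occurs for one of them. Hence

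$$\mathbb P(f_*+G\in\mathcal N_{\mathfrak t})\le\exp(\mathbf C\lambda^{1/2})\,(2\pi)^{-\lambda/2}\xrightarrow[\lambda\to\infty]{}0.$$

This proves assertion (1).

For assertion (2), take $r>s$ and an integer $q\ge r+n/2$. The sets $\mathcal N_{\mathfrak t}\cap H^s_\Omega$ are closed in $H^s_\Omega$. Suppose that one of them contained a ball centered at some $f_*$. It would then contain $f_*+\varepsilon\chi G_r$ with positive probability for small $\varepsilon>0$, contrary to what we have just proved. So these sets have empty interior, and Baire's theorem concludes the proof. $\square$

**Proof of Theorem 3.2.** The speeds have the same lens data, because $f$ is revealing. Under (H2), Theorem 2.3 gives $c'=c$. Under (H1), the same conclusion follows from the next lemma, which is a form of a classical theorem of Mukhometov [17] and Croke [4]. The Appendix recalls Croke's argument, in order to check that nothing need be assumed about $c'$.

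**Lemma 3.3.** *Let $c,c'\in\mathcal C$ have the same lens data, with $c$ non-trapping. Then $c'$ is non-trapping. If $c$ satisfies (H1), then $c'=c$.*

Once $c'=c$, Theorem 2.2 gives $f'=f$. $\square$

### 3.2. Functional estimation of $c(\cdot)$

We now remove (H1) and (H2), at the price of comparing only sources that have a stationary fine structure. Fix a compact convex set $K$ and an open set $O$, with $K\subset O$ and $\overline O\subset\Omega$. For $a\in C_c^\infty(\mathbb R^n\times(\mathbb R^n\setminus0))$, define the quadratic variation at scale $h$ by

$$Q_h(a;w):=\int\big(a(x,hD)w\big)\,\overline w\,\mathrm dx.$$

The symbol $a$ plays the role of the weight and of the filter in [2]. All limits below are taken along $h=1/j$, $j\to\infty$.

Let $r>1$ and $\sigma>0$. We say that $f\in H^1_\Omega\cap H^{r-1/4}$ has *texture* $(r,\sigma)$ if, for every $a$ supported over $O$,

$$h^{-2r}Q_h(a;f)\longrightarrow\sigma^2\iint a(x,\xi)\,|\xi|^{-2r-n}\,\mathrm dx\,\mathrm d\xi.\tag{8}$$

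The following lemma is proved in the Appendix.

**Lemma 3.4.** *Suppose that $\chi=1$ on $O$ and that $f_*\in H^s_\Omega$ for some $s>r$. Then $f_*+\sigma\chi G_r$ almost surely has texture $(r,\sigma)$.*

Let $a$ be supported over $\Omega_e$, and let $\theta\in C_c^\infty(\Omega_e)$ be equal to $1$ near the projection of its support. Let $J$ be a smooth Fourier multiplier equal to $|\xi|^{-1}$ for $|\xi|\ge1$. We set

$$w(t):=\theta\,u^c_f(t)+iJ\big(\theta\,\partial_tu^c_f(t)\big).$$

For $|t|<T$, this function can be computed from $\mathcal M_cf$ without knowing $c$, by solving the exterior problem.

**Theorem 3.3.** *Let $c\in\mathcal C$, and let $f$ have texture $(r,\sigma)$. If $\Gamma_{-t}(\operatorname{supp}a)$ lies over $O$, then*

$$h^{-2r}Q_h(a;w(t))\longrightarrow\sigma^2\iint a\cdot(c\circ\Gamma_{-t})^{2r+n-2}\,|\xi|^{-2r-n}\,\mathrm dx\,\mathrm d\xi.$$

Here $c$ is regarded as a function on phase space. Thus one record gives the speed along each ray in $O$ as a function of travel time. The rays themselves are still unknown, but this information is enough to determine $c$.

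**Theorem 3.4.** *Let $c,c'\in\mathcal C$ be equal to $1$ outside $K$. Suppose that $c$ is non-trapping and that $T>\ell_c^*/2$. Let $f$ be revealing with texture $(r,\sigma)$, and let $f'$ have texture $(r',\sigma')$. If $\mathcal M_cf=\mathcal M_{c'}f'$, then*

$$(c',f',r',\sigma')=(c,f,r,\sigma).$$

**Remark.** *By Theorem 3.1 and Lemma 3.4, the hypotheses on $f$ hold almost surely for $f=f_*+\sigma\chi G_r$. Neither $f_*$, nor $r$, nor $\sigma$ has to be known.*

**Proof of Theorem 3.3.** The symbolic calculus provides a first order pseudodifferential operator $\Lambda$ with principal symbol $c(x)|\xi|$, self-adjoint on $L^2(c^{-2}\mathrm dx)$, such that $\Lambda^2+c^2\Delta$ is smoothing. The construction is local, so over $\Omega_e$ the symbol of $\Lambda$ is $|\xi|$, up to order $-\infty$.

Let $\Lambda^-$ be a parametrix of $\Lambda$. The function $u^c_f+i\Lambda^-\partial_tu_f^c$ equals $f$ at $t=0$ and solves $(\partial_t+i\Lambda)v=0$ up to a smooth error. By pseudolocality, $w(t)-e^{-it\Lambda}f$ is smooth near the projection of $\operatorname{supp}a$. Consequently

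$$Q_h(a;w(t))=Q_h(a;e^{-it\Lambda}f)+O(h^\infty).$$

Put $\mu:=2r+1/2$. The symbols $h^{-\mu}a(x,h\xi)$ form a bounded family of order $\mu$. Egorov's theorem ([22], Chapter VIII) and the homogeneity of $\Gamma_t$ give

$$e^{it\Lambda}a(x,hD)e^{-it\Lambda}=(a\circ\Gamma_t)(x,hD)+h^\mu R_h,$$

where $R_h$ is bounded from $H^{r-1/4}$ to $H^{-r+1/4}$, uniformly in $h$.

The group $e^{-it\Lambda}$ is unitary on $L^2(c^{-2}\mathrm dx)$, and $c=1$ on the support of $a$. Hence

$$Q_h(a;w(t))=Q_h\big(c^{-2}\,(a\circ\Gamma_t);f\big)+O(h^{2r+1/2}).$$

By (8), the limit of $h^{-2r}Q_h(a;w(t))$ is

$$\sigma^2\iint(a\circ\Gamma_t)\,c^{2r+n-2}\,(c|\xi|)^{-2r-n}\,\mathrm dx\,\mathrm d\xi.$$

It remains to change variables by $\Gamma_t$. This map preserves $\mathrm dx\,\mathrm d\xi$ and the function $c|\xi|$, which equals $|\xi|$ over $\Omega_e$. $\square$

**Proof of Theorem 3.4.** The lens data agree, and $c'$ is non-trapping by Lemma 3.3. For each $\rho$, the point $\Gamma_{-t}\Gamma'_t\rho$ is independent of $t$ for $t$ large and positive. It is also independent of $t$ for $t$ large and negative. The two values coincide because the lens data agree. Call this common value $\kappa(\rho)$.

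The map $\kappa$ is a symplectic diffeomorphism of $\mathbb R^n\times(\mathbb R^n\setminus0)$, whose inverse is obtained by exchanging $c$ and $c'$. It satisfies

$$(c|\xi|)\circ\kappa=c'|\xi|.\tag{9}$$

If $\rho$ lies over the complement of the convex set $K$, one of the two half-lines issued from $\rho$ misses $K$. The two flows coincide on this half-line, so $\kappa(\rho)=\rho$. Being a bijection, $\kappa$ therefore preserves the set of points over $K$, and also the set of points over $O$.

Let $\rho$ lie over $O$, and choose $\tau$ with $\ell^*_c/2<\tau<T$. For one of the values $t=\pm\tau$, the point $\Gamma'_t\rho$ lies over $\Omega_e$. Then $\kappa=\Gamma_{-t}\Gamma'_t$ near $\rho$.

Apply Theorem 3.3 to both pairs, with $a\ge0$ nonzero and supported near $\Gamma'_t\rho$. By (2), the function $w(t)$ is the same for both. The two limits are finite and positive, so $r=r'$. Letting $a$ vary, we get

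$$\sigma^2\,c(\kappa(\rho))^{2r+n-2}=\sigma'^2\,c'(\rho)^{2r+n-2}.$$

A point $\rho$ over $O\setminus K$ gives $\sigma=\sigma'$. Hence $c\circ\kappa=c'$ over $O$, and therefore everywhere.

Dividing (9) by this equality, we find $|\xi|\circ\kappa=|\xi|$. A symplectic map that preserves $|\xi|$ commutes with the Hamiltonian flow of $|\xi|$, which is motion along straight lines. Every line leaves $K$, and $\kappa$ is the identity outside $K$. Thus $\kappa$ is the identity everywhere, and $c=c'$. Theorem 2.2 then gives $f=f'$. $\square$

## 4. Final remark

These results answer the uniqueness question for typical sources. They do not decide whether every nonzero source determines the speed. The proof uses the finite smoothness of $f$, so it says nothing about sources in $C^\infty$, and it gives no stability estimate.

Hypotheses (H1) and (H2) serve only to pass from the lens data to the speed. Any further lens rigidity theorem in the conformal class would extend Theorem 3.2, with the same exceptional set.

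## Appendix

**Proof of Lemma 3.1.** Consider the real functions $\varphi\in L^2(\mathbb R/\mathbb Z)$ for which $Lg_\varphi$ satisfies (4). Since $L$ is bounded on $L^2$, they form a Fréchet space for the norm $\|\varphi\|_{L^2}$ and the seminorms $\|\langle\zeta\rangle^j\widehat{Lg_\varphi}\|_{L^2(V)}$. This space contains the smooth functions, and by (5) it is contained in $H^1(\mathbb R/\mathbb Z)$. The closed graph theorem gives an integer $k\ge1$ such that

$$\|\varphi\|_{H^1}\le\mathbf C\big(\|\varphi\|_{L^2}+\|\langle\zeta\rangle^k\widehat{Lg_\varphi}\|_{L^2(V)}\big).$$

Let $\varphi\in E_\lambda$. Then $\|\varphi\|_{H^1}\ge\lambda\|\varphi\|_{L^2}$, and $\|Lg_\varphi\|_{H^j}\le\mathbf C\lambda^j\|\varphi\|_{L^2}$ for $j=0$ and $j=2k$.

Split $V$ at $|\zeta|=\lambda^{1/(2k)}$, and apply the Cauchy–Schwarz inequality on the outer part. This yields

$$\lambda\|\varphi\|_{L^2}\le\mathbf C\lambda^{1/2}\|\varphi\|_{L^2}+\mathbf C\,|Lg_\varphi|_\lambda^{1/2}\big(\lambda^{2k}\|\varphi\|_{L^2}\big)^{1/2}.$$

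For large $\lambda$ we obtain $|Lg_\varphi|_\lambda\ge\mathbf C^{-1}\lambda^{2-2k}\|\varphi\|_{L^2}$, which implies (6). $\square$

**Proof of Lemma 3.2.** The operator $P=-c^2\Delta$ is self-adjoint on $L^2(c^{-2}\mathrm dx)$, with quadratic form $\int|\nabla v|^2$. For $j=-1,0,1$, the norm $\|(1+P)^{j/2}v\|$ is equivalent to the $H^j$ norm. The constants depend only on $R$, since multiplication by $c^{\pm2}$ is bounded on $H^1$.

By the spectral theorem, the wave group $U_c(t)$ is bounded on $\mathcal E^1:=H^1\times L^2$ and on $\mathcal E^0:=L^2\times H^{-1}$, uniformly for bounded $t$. Duhamel's formula, with source term $(c^2-\tilde c^2)\Delta\tilde u\in H^{-1}$, gives

$$\|U_c(t)-U_{\tilde c}(t)\|_{\mathcal E^1\to\mathcal E^0}\le\mathbf C\|c-\tilde c\|_{C^1}.$$

Now $z_g(t)$ is the first component of $U_{c'}(t-\tau)U_c(\tau)(g,0)$. Hence the operators $L_{c,c'}$ are uniformly bounded, and

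$$\|L_{c,c'}-L_{\tilde c,\tilde c'}\|_{H^1\to L^2}\le\mathbf C\big(\|c-\tilde c\|_{C^1}+\|c'-\tilde c'\|_{C^1}\big).$$

By the theorem of Kolmogorov and Tikhomirov [14], a bounded set of $C^{m+1}$ functions supported in $\overline\Omega$ is covered by $\exp(\mathbf C\delta^{-n/m})$ balls of radius $\delta$ in $C^1$. Apply this to $c-1$ and to $c'-1$, with $\delta$ divided by a large constant. Then choose one operator of the given set in each resulting cell that meets it. $\square$

**Proof of Lemma 3.3.** Let $A$ be the set of points of $\overline\Omega\times\mathbb S^{n-1}$ whose forward $c'$-ray leaves $\overline\Omega$. It is nonempty and relatively open.

Such a ray, when reversed, is issued from $\partial_-$. So it spends a time at most $\ell_c^*$ in $\Omega$. Thus $A$ is also the set of points whose $c'$-ray stays outside $\Omega$ for $t\ge\ell^*_c$, and this set is closed. By connectedness, $c'$ is non-trapping.

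Assume (H1), and let $d_c$ and $d_{c'}$ be the two Riemannian distances. A shortest $c'$-path between two boundary points $x$ and $y$ is a $c'$-ray through $\Omega$. It has the same length as a $c$-ray with the same endpoints. Therefore $d_{c'}(x,y)=d_c(x,y)$.

Santaló's formula reads

$$\int_{\partial_-}\int_0^{\ell_c(v)}F(\Gamma_tv)\,\mathrm dt\ |e\cdot\nu|\,\mathrm dv=|\mathbb S^{n-1}|\int_\Omega F\,c^{-n}\,\mathrm dx,$$

for continuous functions $F$ of $x$. Taking $F=1$ for both speeds, we get $\int_\Omega c^{-n}=\int_\Omega c'^{-n}$.

Next take $F=c/c'$. The inner integral is the $c'$-length of a $c$-ray, so it is at least $\ell_c(v)$. If $\pi$ is the probability measure on $\Omega$ proportional to $c^{-n}\mathrm dx$, we have obtained

$$\int F\,\mathrm d\pi\ge1=\int F^n\,\mathrm d\pi.$$

The equality case of Jensen's inequality gives $F=1$. $\square$

**Proof of Lemma 3.4.** The spectral representation of $G_r$ gives

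$$\mathbb E\,Q_h(a;G_r)=\iint a(x,h\xi)\langle\xi\rangle^{-2r-n}\,\mathrm dx\,\mathrm d\xi.$$

After multiplication by $h^{-2r}$, this converges to the integral in (8).

Let $\tilde a(\eta,\xi):=\int e^{-ix\cdot\eta}a(x,\xi)\,\mathrm dx$. Wick's formula bounds the variance of $Q_h(a;G_r)$ by

$$2\iint|\tilde a(\eta-\xi,h\xi)|^2\,\langle\xi\rangle^{-2r-n}\langle\eta\rangle^{-2r-n}\,\mathrm d\xi\,\mathrm d\eta.$$

On the support of the integrand, $|\xi|$ is of order $1/h$. Moreover, $\tilde a$ decreases rapidly in its first variable. Set $D_h(a):=h^{-2r}\big(Q_h(a;G_r)-\mathbb E\,Q_h(a;G_r)\big)$. Peetre's inequality gives an integer $M$ such that, for $a$ supported in a fixed compact set,

$$\mathbb E|D_h(a)|^2\le\mathbf C\|a\|_{C^M}^2\,h^n.$$

To treat all symbols at once, fix a cutoff $\beta\in C_c^\infty(O\times(\mathbb R^n\setminus0))$. Let $(e_p)_{p\in\mathbb Z^{2n}}$ be the Fourier basis of a cube containing its support in its interior. Since $n\ge2$, the sum

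$$\sum_{j\ge1}\ \sum_{p}\langle p\rangle^{-2M-2n-1}\,|D_{1/j}(\beta e_p)|^2$$

has finite expectation. So the inner sum tends to zero almost surely.

Expand any $a$ supported in $\{\beta=1\}$ in this basis. The Cauchy–Schwarz inequality shows that $D_h(a)\to0$ for all such $a$ simultaneously. Countably many cutoffs suffice to reach every symbol supported over $O$.

Replacing $G_r$ by $\chi G_r$ changes $Q_h$ by $O(h^\infty)$. Indeed, $\chi=1$ on $O$, the kernel of $a(x,hD)$ decreases rapidly away from the diagonal, and $\int|G_r(y)|\langle y\rangle^{-n-1}\mathrm dy<\infty$ almost surely.

Finally, $a(x,hD)$ has norm $O(h^{s_1+s_2})$ from $H^{s_1}$ to $H^{-s_2}$. We have $f_*\in H^s$ with $s>r$, and $\chi G_r\in H^{s'}$ for every $s'<r$. The terms of $Q_h(a;f_*+\sigma\chi G_r)$ that involve $f_*$ are therefore $o(h^{2r})$. This proves (8). $\square$
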